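\documentclass[11pt]{article}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[colorlinks=true,allcolors=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbf C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\sD}{\mathsf D}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\enspace}

\title{\bfseries Area-minimizing hypersurfaces with arbitrary closed singular sets}
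\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $n\ge8$, we show that every closed subset of $\R^{n-7}$ is the singular set of an area-minimizing hypersurface in $\R^{n+1}$ with respect to a smooth, conformally flat metric. The metric can be taken arbitrarily close to the Euclidean metric, and the two agree to infinite order on the singular set. Such singular sets were obtained by Simon for stable hypersurfaces, and fractal examples were obtained by Liu for minimizing currents of higher codimension. Our result answers Almgren's question on Cantor type singular sets in codimension one, for smooth metrics and in every dimension in which such sets can occur. We also realize arbitrary compact singular sets on closed manifolds, both in any nonzero homology class of codimension one and on the boundary of an isoperimetric region.
\end{abstract}

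\section{Introduction}\label{sec:introduction}

Let $g_0$ be the Euclidean metric on $\R^{n+1}=\R^{m+1}\times\R^\ell$, whose points we write as $(x,y)$. The boundary $M$ of an open set of locally finite perimeter is \emph{area-minimizing} for a metric $g$ if its mass cannot be lowered by adding a compactly supported integral cycle. We write $\sing M$ for the set of points near which $M$ is not a smooth hypersurface.

A hypercone $\bC\subset\R^{m+1}$ is called \emph{admissible} if it is not flat, is smooth away from the origin, and is strictly stable and strictly minimizing in the sense of Hardt--Simon~\cite{HS}. The Simons cone $\{|x'|=|x''|\}\subset\R^4\times\R^4$ is admissible \cite{BDG,HS}.

Our main theorem reads as follows.

\begin{theorem}\label{thm:main}
Let $\bC\subset\R^{m+1}$ be an admissible cone, let $\ell\ge1$, and let $K\subset\R^\ell$ be closed. For every $\eta>0$ and every integer $k\ge0$, there are a smooth function $f$ on $\R^{n+1}$ with $\|f\|_{C^k}<\eta$ and an open set $E$ such that $M=\partial E$ is area-minimizing for $g=e^{2f/n}g_0$ and
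\begin{equation}\label{eq:main}
\sing M=\{0\}\times K.
\end{equation}
The tangent cone at each singular point is $\bC\times\R^\ell$. The function $f$ vanishes to infinite order on $\R^{m+1}\times K$. In the region $\{|x|\ge3\}$ one has $f=0$ and $M=\bC\times\R^\ell$.
\end{theorem}

The construction can be transplanted to closed manifolds.

\begin{theorem}\label{thm:closed}
Let $N$ be a closed connected smooth manifold of dimension $n+1\ge9$. Identify a coordinate chart of $N$ with $\R^8\times\R^{n-7}$, and let $K\subset\R^{n-7}$ be compact.
\begin{enumerate}
\item[\textup{(i)}] If $N$ is oriented and $0\ne\alpha\in H_n(N;\mathbb Z)$, there is a smooth metric for which $\alpha$ contains exactly one mass-minimizing integral current, and this current has singular set $\{0\}\times K$.
\item[\textup{(ii)}] There are a smooth metric on $N$ and an isoperimetric region of half the total volume whose boundary has singular set $\{0\}\times K$.
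\end{enumerate}
\end{theorem}

A few comments relate these statements to earlier work.

\begin{itemize}
\item[-] The singular set of an $n$-dimensional minimizing hypersurface has dimension at most $n-7$, and it is discrete when $n=7$; see Federer~\cite{Federer}. It is countably $(n-7)$-rectifiable by Simon~\cite{Simon95}, with locally finite measure by Naber--Valtorta~\cite{NV}. Theorem~\ref{thm:main}, applied to the Simons cone, shows that for $n\ge8$ it can have any Hausdorff dimension in $[0,n-7]$. It can also be a Cantor set of positive $(n-7)$-dimensional measure.

\item[-] Almgren asked whether the singular set of an area-minimizing current can be a Cantor type set, possibly of noninteger dimension \cite[Problem~5.4]{Problems}. The closest earlier result is that of Simon~\cite{Simon23}, who obtained \eqref{eq:main} for strictly stable minimal hypersurfaces in smooth metrics, starting from quadratic cones. That paper does not show that the examples minimize area. Liu~\cite{Liu} constructed minimizing currents with fractal singular sets in higher codimension. We know of no earlier minimizing example in codimension one. The question for real analytic metrics, including $g_0$, is not addressed here.

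\item[-] Homologically minimizing hypersurfaces with isolated singularities were constructed by Smale~\cite{Smale} and Zhang~\cite{Zhang}, and singular isoperimetric regions by Niu~\cite{Niu}. Sz\'ekelyhidi~\cite{Sz} constructed minimal hypersurfaces of Euclidean space having an isolated singularity with tangent cone $\bC\times\R$.

\item[-] Our construction has parallels with the strategy used by Han--Jiang--Wang--Xiong--Zhang~\cite{HJWXZ} for the Yamabe equation. They insert bubbles into a singular background, at scales far below the distance to the singular point. They hold the bubbles in place by a change of metric that is flat to infinite order at that point, and they show that a nondegeneracy property of the background survives the insertions. Here the background is $\bC\times\R^\ell$, the bubbles are Hardt--Simon hypersurfaces, and the property that survives is a strict form of calibration.
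\end{itemize}

\subsection*{Overview of the proofs}

Let $S$ be the smooth minimal hypersurface of Hardt and Simon on one side of $\bC$. Over each $y\notin K$ we replace the cone by the bubble $\eps(y)S$, where $\eps$ vanishes to infinite order on $K$. This geometric picture is Simon's~\cite{Simon23}, and related approximate solutions appear in \cite{Sz}.

The resulting hypersurface is not minimal. Its mean curvature varies at the scale $\eps(y)$ and cannot yet be absorbed by a smooth metric. We therefore add infinitely many corrections, each of which improves the error by one power of $|x|$. As in \cite{HJWXZ} and in Borel's classical summation, the size of the support of each correction is chosen after the preceding hypersurface has been fixed. The final error vanishes to infinite order in $|x|$, and a smooth conformal factor cancels it.

To prove that the hypersurface minimizes, we construct a subcalibration in the sense of De Philippis--Paolini~\cite{DP}. Away from the hypersurface it is the unit normal $\xi$ of the Hardt--Simon foliation. This field is invariant under dilations, so it does not depend on $\eps(y)$. Near the hypersurface we use a second field, built from strict stability, whose divergence has a strict sign. The main point is to choose this field together with the width of the neighborhood, so that the transition to $\xi$ also produces divergence of the correct sign. The transition is a vector field counterpart of the barrier constructions in \cite{HS}. All the inequalities are strict and scale invariant, so they persist when the scale varies with $y$.

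Section~\ref{sec:insertion} states the insertion proposition and derives Theorem~\ref{thm:main} from it. Section~\ref{sec:bubble} studies a single bubble. Section~\ref{sec:correction} constructs the corrected hypersurface, and Section~\ref{sec:insertion-proof} constructs the metric and the subcalibration. Theorem~\ref{thm:closed} is proved in Section~\ref{sec:closed}.

\medskip\noindent\textbf{Constants and uniformity.}
The constants $c,C>0$ may depend on $\bC$, on $\ell$, and on the constants in \eqref{eq:scale}, but not on the individual function $\eps$. The notation $O_*(|x|^\beta)$ means that the $i$th derivatives are $O(|x|^{\beta-i})$ for every $i\ge0$. We fix a smooth nonincreasing function $\chi$ equal to one on $[0,1]$ and to zero on $[2,\infty)$.

\section{Insertion of the bubbles and proof of the main theorem}\label{sec:insertion}

We begin by recalling what is needed from \cite[Theorems~2.1 and 3.2]{HS}. The complement of $\bC$ has two components $U_\pm$. Each contains a smooth, connected, properly embedded minimal hypersurface $S_\pm$ at distance one from the origin. The position vector is nowhere tangent to $S_\pm$, and the dilates of $S_\pm$ foliate $U_\pm$.

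Let $\varphi>0$ be the first eigenfunction of the Jacobi operator of the link of $\bC$. Strict stability means that there are Jacobi fields $\psi=|x|^\gamma\varphi$ and $|x|^{\gamma'}\varphi$ on $\bC$ with
\begin{equation}\label{eq:roots}
\gamma'<-\frac{m-2}2<\gamma<0,\qquad \gamma+\gamma'=2-m.
\end{equation}
The degrees of the homogeneous Jacobi fields on $\bC$ are called indicial roots. They form a discrete set that does not meet $(\gamma',\gamma)$. We put $d:=1-\gamma>1$.

Orient $\bC$ by the normal pointing into $U_+$. Since $\bC$ is strictly minimizing, $S_\pm$ is, outside a ball, the normal graph over $\bC$ of
\begin{equation}\label{eq:leaf}
v_\pm=\pm c_\pm\psi+O_*(|x|^{\gamma-\delta_0}),\qquad c_\pm,\delta_0>0.
\end{equation}
The derivative bounds here follow from interior estimates.

Let $\xi$ be the unit normal to the foliation formed by $\bC$ and the dilates of $S_\pm$, oriented consistently with $\bC$. It is homogeneous of degree zero, continuous on $\R^{m+1}\setminus\{0\}$, and smooth off $\bC$. The leaves are minimal, so $\dv\xi=0$ in the sense of distributions. We also write $\xi$ for the field $(\xi(x),0)$ on $\R^{n+1}$.

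Our bubble is $S:=S_+$. We denote its points by $p$ and its normal by $\nu=\xi|_S$. Thus $|p|\ge1$, and $\nu$ points away from the side containing the origin.

We next describe the criterion for minimality. Let $E$ be an open set of locally finite perimeter in an $(n+1)$-dimensional Riemannian manifold $\Omega$. A \emph{subcalibration} of $E$ is a vector field $X$ that is continuous and has locally bounded distributional divergence outside a closed set $Z$ with $\cH^n(Z)=0$, and satisfies
\begin{equation}\label{eq:subcal}
|X|\le1,\qquad X=\nu_E\ \text{ on }\partial^*E\setminus Z,\qquad
\dv X\le0\ \text{ in }E,\qquad \dv X\ge0\ \text{ in }\Omega\setminus E.
\end{equation}
Here $\nu_E$ is the outer normal, and the last two inequalities are understood almost everywhere.

The effect of a conformal change is as follows. Suppose that $X$ has the divergence signs in \eqref{eq:subcal} for a metric $g_1$, and that
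\begin{equation}\label{eq:weighted}
|X|_{g_1}\le e^f,\qquad X=e^f\nu_E\ \text{ on }\partial^*E\setminus Z.
\end{equation}
Then $e^{-(n+1)f/n}X$ is a subcalibration for $e^{2f/n}g_1$, because it has the same flux form as $X$.

\begin{lemma}\label{lem:comparison}
Let $X$ be a subcalibration of $E$, and let $q\ge1$ be an integer. Suppose that $u\in BV_{\rm loc}(\Omega)$ agrees with $q\one_E$ outside a compact subset of an open set $W\Subset\Omega$. Then
\[
|Du|(W)\ge qP(E;W).
\]
If equality holds, then $|X|=1$ almost everywhere in $W$ with respect to $|Du|$.
\end{lemma}

\begin{proof}
Let $\bar u=\min\{\max\{u,0\},q\}$, so that $|D\bar u|\le|Du|$ and $(\bar u-q\one_E)\dv X\ge0$. Let $0\le\zeta\le1$ be smooth and vanish near $Z\cap\overline W$. The field $\zeta X$ is continuous with bounded divergence, so mollification justifies the integration by parts
\[
-\int_W\zeta X\cdot dD\bar u-q\int_{W\cap\partial^*E}\zeta\,d\cH^n
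=\int_W(\bar u-q\one_E)\dv(\zeta X)\ge-q\|\nabla\zeta\|_{L^1(W)}.
\]
Since $\cH^n(Z)=0$, we can let $\zeta\to1$ off $Z$ with $\|\nabla\zeta\|_{L^1(W)}\to0$. Hence
\[
qP(E;W)\le\int_W|X|\,d|D\bar u|\le\int_W|X|\,d|Du|\le|Du|(W).\qedhere
\]
\end{proof}

The insertion result concerns positive scale functions. Let $\cF$ be a family of smooth functions $\eps:\R^\ell\to(0,1]$ such that
\begin{equation}\label{eq:scale}
|\partial^\alpha\eps|\le C_{\alpha,\delta}\,\eps^{1-\delta}
\qquad\text{for every multiindex $\alpha$ and every $\delta>0$},
\end{equation}
with the same constants for all members of the family.

\begin{proposition}\label{prop:insertion}
There is $\tau_0>0$ with the following property. For each $\eps\in\cF$ with $\eps\le\tau_0$, there are a smooth function $f$, an open set $E\subset\R^{n+1}$ with smooth boundary $M$, and a vector field $X$ such that:
\begin{enumerate}
\item[\textup{(a)}] $|\nabla^if|\le C_i\,\eps(y)^{1/2}$ for all $i\ge0$. In $\{|x|\ge3\}$ one has $f=0$ and $M=\bC\times\R^\ell$.
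\item[\textup{(b)}] The slice of $M$ over $y$ is
\[
M_y=\{\eps(y)(p+|p|w(p,y)\nu(p)):p\in S\},\qquad |p|^i|\nabla_S^iw|\le C_i\,\eps(y)^{1/2}.
\]
Moreover, $M$ has an embedded normal neighborhood of width $c|x|$, and its second fundamental form satisfies $|x|^{i+1}|\nabla^iA|\le C_i$.
\item[\textup{(c)}] $X=(1-\zeta)\xi+X'$, where $\zeta$ and $X'$ are smooth, $\zeta=1$ within distance $c|x|$ of $M$, and
\[
|x|^i\bigl(|\nabla^i\zeta|+|\nabla^iX'|\bigr)\le C_i.
\]
\item[\textup{(d)}] With respect to $g_0$, the field $X$ satisfies \eqref{eq:weighted} and has the divergence signs in \eqref{eq:subcal}, with $Z=\{x=0\}$.
\end{enumerate}
\end{proposition}

The proof occupies Sections~\ref{sec:bubble}--\ref{sec:insertion-proof}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\step{Step 1. The scale function.}
By Whitney's construction, there is a smooth function $\phi\ge0$ on $\R^\ell$ with zero set $K$ that is bounded together with each of its derivatives. Put $\eps_0=e^{-1/\phi}$, extended by zero on $K$. Then
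\[
|\partial^\alpha\eps_0|\le C_\alpha\phi^{-2|\alpha|}e^{-1/\phi}\le C_{\alpha,\delta}\,\eps_0^{1-\delta}.
\]
The functions $\tau(\eps_0+t)$, with $0<\tau\le1/2$ and $0<t\le1$, therefore form a family satisfying \eqref{eq:scale}.

Fix $\tau\le\min\{1,\tau_0\}/2$ so small that (a) gives $\|f\|_{C^k}\le\eta/2$. Let $f_t,E_t,M_t,X_t$ be the objects given by Proposition~\ref{prop:insertion}.

\step{Step 2. The limit.}
Let $t\downarrow0$ along a suitable sequence. By (a), $f_t$ converges in $C^\infty_{\rm loc}$ to a smooth function $f$ with $|\nabla^if|\le C_i\,\eps_0^{1/2}$. In particular, $f$ vanishes to infinite order on $\R^{m+1}\times K$.

By (b), the hypersurfaces $M_t$ converge smoothly and with multiplicity one in $\{x\ne0\}$. They stay away from each point $(0,y)$ with $y\notin K$. The limit is the boundary $M$ of an open set $E$, and it is smooth outside $\{0\}\times K$. Its slices over $K$ are equal to $\bC$, and its other slices satisfy (b) with $\eps=\tau\eps_0$.

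For $0<\rho\le1$, the bounds in (b) show that the area of $M\cap\{\rho\le|x|\le2\rho\}$ over a bounded set of $y$ is $O(\rho^m)$. Thus $E$ has locally finite perimeter.

\step{Step 3. Minimality.}
By (c), the fields $X_t$ and their divergences converge locally uniformly in $\{x\ne0\}$. The limit $X$ satisfies (d), and it is smooth near $M\setminus(\{0\}\times K)$. Since $\cH^n(\{x=0\})=0$, we obtain a subcalibration of $E$ for $g=e^{2f/n}g_0$.

Every compactly supported integral $n$-cycle in $\R^{n+1}$ is the boundary of a compactly supported integer valued $BV$ function. Lemma~\ref{lem:comparison} with $q=1$ now shows that $M$ is area-minimizing.

\step{Step 4. The singular points.}
Let $y_0\in K$, and dilate $M$ about $(0,y_0)$ by the factor $1/\lambda$. Over a bounded set of $y$, each slice of the dilated hypersurface is either $\bC$ or a graph over $(\eps/\lambda)S$ of relative height $O(\eps^{1/2})$. Since $\eps_0$ is flat at $y_0$, we have $\eps/\lambda\to0$ uniformly there as $\lambda\downarrow0$. The dilations therefore converge to $\bC\times\R^\ell$, which is not a plane. This proves \eqref{eq:main}.
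\end{proof}

\section{Linear theory and a strict subcalibration for one bubble}\label{sec:bubble}

Throughout this section we work in $\R^{m+1}$. Let $L=\Delta_S+|A_S|^2$ be the Jacobi operator of $S$. Dilations generate the positive Jacobi field $J=p\cdot\nu$. By \eqref{eq:leaf},
\begin{equation}\label{eq:J}
J=c_+d\,\psi+O_*(|p|^{\gamma-\delta_0}),
\end{equation}
after decreasing $\delta_0$ and identifying the end of $S$ with that of $\bC$. We put
\[
\cL u:=J^{-2}\dv_S(J^2\nabla u)=J^{-1}L(Ju),\qquad Y_0:=-\nabla\log J.
\]
Let $C^{i,1/2}_\beta(S)$ be the usual weighted H\"older space of functions of size $O(|p|^\beta)$.

\begin{lemma}\label{lem:inverse}
If $\beta>\gamma'$ is not an indicial root, then $L$ has a linear right inverse $G_\beta$ that is bounded from $C^{i,1/2}_{\beta-2}(S)$ to $C^{i+2,1/2}_\beta(S)$ for every $i\ge0$.
\end{lemma}

\begin{proof}
We use the Fredholm theory on asymptotically conical manifolds; see \cite{LM}, and \cite{Marshall} for H\"older spaces. It states that if $\beta$ is not an indicial root, then $L:C^{2,1/2}_\beta\to C^{0,1/2}_{\beta-2}$ is Fredholm, and its range is the annihilator of the Jacobi fields in $C^{2,1/2}_{2-m-\beta}$.

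By \eqref{eq:roots}, $2-m-\beta<\gamma$. If $u$ is such a Jacobi field, then $\cL(u/J)=0$ and $u/J\to0$ at infinity. The maximum principle gives $u=0$. Thus $L$ is onto with finite dimensional kernel, and it has a bounded right inverse. The higher estimates are the scaled Schauder estimates.
\end{proof}

Let $s$ be the signed distance to $S$, positive in the direction of $\nu$, and let $\pi$ be the nearest point projection. Both are smooth where $|s|/|x|$ is small. For large $|x|$ this region contains $\bC$, across which $\xi$ need not be smooth. The following expansion is all that we need.

\begin{lemma}\label{lem:xi}
As $|s(x)|/|x|\to0$,
\begin{equation}\label{eq:xi}
\xi(x)=\nu(\pi x)+sY_0(\pi x)+o(|s|/|x|),
\end{equation}
uniformly in $x$.
\end{lemma}

\begin{proof}
Over a bounded part of $S$, the dilate $(1+t)S$ is the normal graph of $tJ+O(t^2)$, with the error bounded in $C^1$. Its normal is $\nu-t\nabla J+O(t^2)$, which proves \eqref{eq:xi} for bounded $x$. It remains to treat the case in which also $|x|\to\infty$.

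Label the leaf $\lambda S_\pm$ by $t=\pm c_\pm\lambda^d$, and label the cone by $t=0$. Over points $z\in\bC$ with $\lambda/|z|$ small, this leaf is the graph of $v_t(z)=\lambda v_\pm(z/\lambda)$. For $t\ne0$, \eqref{eq:leaf} gives
\[
\partial_tv_t=\psi+o(\psi),\qquad \nabla\partial_tv_t=\nabla\psi+o(\psi/|z|)
\qquad\text{as }\lambda/|z|\to0.
\]

Suppose that $x$ lies over $z$ on the leaf $t$, and let $x'\in S$ lie over the same point. Then $\lambda/|z|\to0$ for all the leaves between $x'$ and $x$. Integration from $c_+$ to $t$ yields
\[
\nabla v_t-\nabla v_{c_+}=(v_t-v_{c_+})\bigl(\nabla\log\psi+o(1/|z|)\bigr).
\]
Both graphs have slope $o(1)$ and height $o(|z|)$. Hence
\[
\xi(x)-\nu(x')=-(v_t-v_{c_+})\bigl(\nabla\log\psi+o(1/|z|)\bigr).
\]
Finally, $s=(1+o(1))(v_t-v_{c_+})$ and $|x'-\pi x|=o(|s|)$. By \eqref{eq:J}, we also have $\nabla\log J=\nabla\log\psi+o(1/|z|)$. These relations give \eqref{eq:xi}.
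\end{proof}

Given a function $F$ without critical points, a function $a$, and a vector field $Y$, we define
\begin{equation}\label{eq:near-field}
\cX(F,a,Y):=(1-aF^2)\mathbf n+FY^\top,\qquad
\mathbf n=\frac{\nabla F}{|\nabla F|},\qquad Y^\top=Y-(Y\cdot\mathbf n)\mathbf n.
\end{equation}
Then
\begin{equation}\label{eq:near-norm}
|\cX(F,a,Y)|^2\le1-F^2\bigl(2a-|Y|^2-a^2F^2\bigr).
\end{equation}
The next lemma contains the nondegeneracy that will survive the insertion.

\begin{lemma}\label{lem:model}
There are constants $c_0,c_1,R_0>0$ and, on $\cT=\{|s|<c_0|x|\}$, smooth functions $h,a$ and a smooth vector field $Y$ with the following properties.

First, $h\ge c_1|x|$, and $h,a,Y$ are $O_*(|x|)$, $O_*(|x|^{-2})$, $O_*(|x|^{-1})$, respectively. For $|x|\ge R_0$ they are restrictions of homogeneous fields of degrees $1,-2,-1$, defined on a conical neighborhood of $\bC$.

Second, the field $\cX_0=\cX(s,a,Y)$ satisfies on $\cT$
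\begin{align}
2a-|Y|^2-a^2s^2&\ge c_1|x|^{-2},\label{eq:M1}\\
\nabla s\cdot\nabla(\dv\cX_0)&\ge c_1|x|^{-2},\label{eq:M2}\\
(\xi-\cX_0)\cdot(\nabla s-s\nabla\log h)&\ge c_1s^2|x|^{-2}.\label{eq:M3}
\end{align}
\end{lemma}

\begin{proof}
\step{Step 1. A strict subsolution.}
By \eqref{eq:J},
\[
\cL\log|p|=(m-2+2\gamma+o(1))|p|^{-2}\qquad\text{as }|p|\to\infty,
\]
and the coefficient is positive by \eqref{eq:roots}. Choose a smooth compactly supported function $\omega$ on $S$ such that $d\,\cL\log|p|+\omega\ge c|p|^{-2}$ everywhere. Fix $\beta\in(\gamma',\gamma)$ and set
\[
u:=d\log|p|+J^{-1}G_\beta(J\omega).
\]
Then
\begin{equation}\label{eq:u}
\cL u\ge c|p|^{-2},\qquad u=d\log|p|+O_*(|p|^{\beta-\gamma}).
\end{equation}

\step{Step 2. The data on $S$.}
For a small constant $\kappa>0$, define
\[
h:=Je^u,\qquad Y:=Y_0+\kappa\nabla u,\qquad a:=\tfrac12|Y|^2+\kappa^2|p|^{-2}.
\]
Since $\gamma+d=1$, the function $h$ is comparable to $|p|$. The equation $LJ=0$ reads $\dv_SY_0=|A_S|^2+|Y_0|^2$, and the definition of $h$ gives $Y_0+\nabla\log h=\nabla u$. Therefore
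\begin{equation}\label{eq:three}
\begin{aligned}
2a-|Y|^2&=2\kappa^2|p|^{-2},\\
\dv_SY-|A_S|^2-2a&=\kappa\cL u-\kappa^2|\nabla u|^2-2\kappa^2|p|^{-2},\\
a-\tfrac12|Y_0|^2+(Y-Y_0)\cdot\nabla\log h&=(\kappa+\tfrac12\kappa^2)|\nabla u|^2+\kappa^2|p|^{-2}.
\end{aligned}
\end{equation}
By \eqref{eq:u}, we can fix $\kappa$ so that all three expressions are at least $c|p|^{-2}$.

\step{Step 3. Extension off $S$.}
Extend $h,a,Y$ constantly along the normals of $S$. By \eqref{eq:J} and \eqref{eq:u}, they are asymptotic, with all scale invariant derivatives, to homogeneous data on $\bC$. Extend those data constantly along the normals of $\bC$.

For large $R_0$, use a cutoff in $R_0/2\le|x|\le R_0$ to pass from the first extension to the second. The left sides of \eqref{eq:three}, with $Y^\top$ in place of $Y$ in the last two lines, remain at least $c|p|^{-2}$ on $S$, for a smaller $c$. Inequality \eqref{eq:M1} follows when $c_0$ is small.

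On $S$ we have $\Delta s=0$ and $\partial_s\Delta s=-|A_S|^2$. Since $Y^\top\perp\nabla s$, it follows that
\[
\partial_s(\dv\cX_0)=\dv_SY^\top-|A_S|^2-2a\qquad\text{on }S.
\]
The next normal derivative is $O(|x|^{-3})$, so \eqref{eq:M2} holds when $c_0$ is small.

Lemma~\ref{lem:xi} and the identity $|\xi|=1$ give
\[
\xi\cdot\nabla s=1-\tfrac12s^2|Y_0|^2+o(s^2/|x|^2),\qquad \xi^\top=sY_0+o(|s|/|x|).
\]
The left side of \eqref{eq:M3} is therefore
\[
s^2\Bigl[a-\tfrac12|Y_0|^2+(Y^\top-Y_0)\cdot\nabla\log h\Bigr](\pi x)+o(s^2/|x|^2).
\]
Decreasing $c_0$ once more proves \eqref{eq:M3}.
\end{proof}

\section{The corrected hypersurface}\label{sec:correction}

We now let the scale vary with $y$ and remove the mean curvature to infinite order in $|x|$. For $\eps\in\cF$ and $(p,y)\in S\times\R^\ell$, put
\[
r:=\eps(y)|p|,\qquad \sD:=|p|\nabla_S.
\]
A function $w(p,y)$ determines the hypersurface
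\begin{equation}\label{eq:ansatz}
M(w):=\{(\Psi(p,y),y)\},\qquad \Psi:=\eps p+rw\,\nu(p).
\end{equation}
Fix $\theta>0$ so small that, whenever $|w|+|\sD w|\le\theta$, each slice of $M(w)$ is an embedded normal graph over $\eps(y)S$. We call such functions $w$ \emph{small}.

All the functions below depend on the choice of $\eps\in\cF$ with $\eps\le\tau_0$. For $b,\mu\ge0$, let $\cA^b_\mu$ be the class of such families of smooth functions, or tensors, on $\{r\le3\}$ for which the seminorms
\[
[u]^b_{\mu,k}:=\sup\ \eps^{1/k}|p|^br^{-\mu}\sum_{i+|\alpha|\le k}|p|^i|\nabla_S^i\partial_y^\alpha u|,\qquad k\ge1,
\]
are finite. The supremum is taken over $(p,y)$ and over $\eps$. Thus each derivative is bounded by $C_\delta|p|^{-b}r^\mu\eps^{-\delta}$ for every $\delta>0$.

We use the following consequences of \eqref{eq:scale}.
\begin{itemize}
\item[-] The classes shrink as $b$ or $\mu$ increases, and they are preserved by $\sD$ and $\partial_y$. Both indices add under multiplication.
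\item[-] One has $r\in\cA^0_1$. The functions $\chi(r/\rho)$ are bounded in $\cA^0_0$, uniformly in $\rho>0$.
\item[-] Since $|p|^{-1}r=\eps$, every element of $\cA^1_1$ is $O(\eps^{1/2})$, together with all its $\sD$ and $\partial_y$ derivatives. A smooth function of finitely many such elements belongs to $\cA^0_0$.
\end{itemize}

We next compute the mean curvature $H$ of $M(w)$, taken to be the divergence of the unit normal. Let $\nu_w$ and $H_y$ be the normal and the mean curvature of the slice over $y$. Decompose
\[
\partial_{y_i}\Psi=V_i\,\nu_w+d_p\Psi(T_i),\qquad D_i:=\partial_{y_i}-T_i,
\]
where $T_i$ is tangent to $S$. Thus $V=(V_1,\dots,V_\ell)$ is the normal velocity of the slices.

Let $F(x,y)$ be the signed distance from $x$ to the slice over $y$, and let $\Pi(x,y)\in S\times\R^\ell$ be the parameter of the nearest point of that slice. Then
\begin{equation}\label{eq:F}
|\nabla_xF|=1,\qquad \partial_{y_i}F=-V_i\circ\Pi.
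\end{equation}
On $M(w)$ we have $\Delta_xF=H_y$ and $\partial_{y_j}\partial_{y_i}F=-D_jV_i$. Expanding $\dv(\nabla F/|\nabla F|)$, we obtain
\begin{equation}\label{eq:error}
\cE(w):=r\sqrt{1+|V|^2}\,H
=rH_y-r\sum_{i,j}\Bigl(\delta_{ij}-\frac{V_iV_j}{1+|V|^2}\Bigr)D_jV_i.
\end{equation}
The principal part of this operator is $-\Lambda$, where
\[
\Lambda v:=|p|\,L(|p|v).
\]

\begin{lemma}\label{lem:structure}
One has $\cE(0)\in\cA^d_2$. Suppose that $1\le b\le d$, $\mu\ge1$, $w\in\cA^b_1$, and $v\in\cA^b_\mu$, and that $w$ and $w+v$ are small. Then $V(w)\in\cA^b_1$, and
\begin{equation}\label{eq:gain}
\cE(w+v)-\cE(w)+\Lambda v\in\cA^b_{\mu+1}.
\end{equation}
\end{lemma}

\begin{proof}
Since $S$ is minimal, scaling gives
\[
rH_y=-\Lambda w+Q(p,w,\sD w,\sD^2w),\qquad \nu_w=\nu+Q'(p,w,\sD w).
\]
The maps $Q$ and $Q'$ are smooth and independent of $\eps$. They vanish at $w=0$ to second and first order, respectively. Their derivatives, taken with $\sD$ in the variable $p$, are bounded on bounded sets of arguments, because $S$ is asymptotically conical. Hence the difference of the values of $Q$ at $w+v$ and at $w$ lies in $\cA^b_1\cdot\cA^b_\mu\subset\cA^b_{\mu+1}$.

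For the normal velocity we have
\[
V_i=(\partial_i\eps)J+(\partial_i\eps)\,p\cdot Q'+\partial_i(rw)\,\nu\cdot\nu_w.
\]
By \eqref{eq:scale} and \eqref{eq:J}, $(\partial_i\eps)J\in\cA^d_1$ and $(\partial_i\eps)p\in\cA^0_1$. Consequently
\[
V(0)\in\cA^d_1,\qquad V(w)\in\cA^b_1,\qquad V(w+v)-V(w)\in\cA^b_{\mu+1}.
\]

The map $\eps^{-1}d_p\Psi$ is a smooth injective function of $(p,w,\sD w)$, and $\partial_{y_i}\Psi\in\cA^0_1$. Therefore $T_i/|p|\in\cA^0_0$, and this field changes by an element of $\cA^b_\mu$ when $w$ is replaced by $w+v$. The last term of \eqref{eq:error} thus belongs to $\cA^d_2$ at $w=0$, and it changes by an element of $\cA^b_{\mu+2}$. This proves the lemma.
\end{proof}

\begin{proposition}\label{prop:formal}
If $\tau_0$ is small, there is a small family $w\in\cA^1_1$ such that $M(w)$ coincides with $\bC\times\R^\ell$ where $r\ge2$, and
\begin{equation}\label{eq:flat-error}
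\cE(w)\in\cA^1_\mu\qquad\text{for every }\mu\ge0.
\end{equation}
\end{proposition}

\begin{proof}
\step{Step 1. The initial hypersurface.}
Outside a ball, $\bC$ is the normal graph over $S$ of $|p|w_{\bC}$, where $w_{\bC}=O_*(|p|^{-d})$. Put
\[
w_0:=(1-\chi(r))w_{\bC}.
\]
On its support $|p|\ge1/\tau_0$. For small $\tau_0$, the function $w_0$ is therefore well defined and satisfies $|w_0|+|\sD w_0|\le\theta/2$. It belongs to $\cA^d_\mu$ for every $\mu$, and Lemma~\ref{lem:structure} gives $\cE(w_0)\in\cA^d_2$.

All later corrections will be supported in $\{r\le1\}$. Hence all the errors vanish for $r\ge2$. Set $b_0=d$.

\step{Step 2. One correction.}
Let $j\ge1$. Suppose that $1<b_{j-1}\le d$ and
\[
w_{j-1}\in\cA^{b_{j-1}}_1,\qquad e:=\cE(w_{j-1})\in\cA^{b_{j-1}}_{j+1}.
\]
Choose $b_j\in(1,b_{j-1})$ so that $\beta=j+2-b_j$ is not an indicial root, and observe that $\beta>\gamma$. For each $y$, define
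\[
v_j(\cdot,y):=|p|^{-1}G_\beta\bigl(|p|^{-1}e(\cdot,y)\bigr),\qquad\text{so that}\qquad \Lambda v_j=e.
\]
The norm of $|p|^{-1}\partial_y^\alpha e(\cdot,y)$ in $C^{i,1/2}_{\beta-2}$ is at most $C\eps^{j+1-\delta}$. The operator $G_\beta$ does not depend on $y$ or on $\eps$. Lemma~\ref{lem:inverse} therefore gives $v_j\in\cA^{b_j}_{j+1}$.

With $v_j$ fixed, we have $[\chi(r/\rho)v_j]^1_{j,j+2}\le C_j\rho$. Choose $0<\rho_j\le1/2$ so that
\begin{equation}\label{eq:summable}
[\chi(r/\rho_j)v_j]^1_{j,j+2}\le2^{-j-1}\theta,
\end{equation}
and put $w_j:=w_{j-1}+\chi(r/\rho_j)v_j$. By \eqref{eq:summable}, every $w_j$ is small.

The function $e-\Lambda(\chi(r/\rho_j)v_j)$ is supported in $\{r\ge\rho_j\}$, so it belongs to $\cA^{b_j}_\mu$ for every $\mu$. By \eqref{eq:gain}, $\cE(w_j)\in\cA^{b_j}_{j+2}$. This completes the induction.

\step{Step 3. Summation.}
By \eqref{eq:summable}, the sequence $w_j$ converges to a small family $w\in\cA^1_1$. For each $j$, the tail $w-w_j$ converges in every seminorm of $\cA^1_{j+1}$. Lemma~\ref{lem:structure}, applied with $b=1$, gives $\cE(w)-\cE(w_j)\in\cA^1_{j+1}$. Since $j$ is arbitrary, \eqref{eq:flat-error} follows.
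\end{proof}

From now on $M=M(w)$, and $E$ is the open set whose slices lie on the same side of $M_y$ as the origin. Thus $F<0$ in $E$. Let
\[
\cT_\eps:=\{(x,y):x/\eps(y)\in\cT\},\qquad s_\eps(x,y):=\eps(y)\,s(x/\eps(y)).
\]
After decreasing $c_0$ and $\tau_0$, the maps $F$ and $\Pi$ are smooth on $\cT_\eps$, and $\frac34|x|\le r\circ\Pi\le\frac54|x|$ there. The next lemma converts our estimates to the ambient coordinates.

\begin{lemma}\label{lem:ambient}
On $\cT_\eps$, for all $i\ge0$,
\begin{equation}\label{eq:F-bounds}
|x|^{i-1}|\nabla_x^i(F-s_\eps)|+|x|^i|\nabla^i\nabla_yF|\le C_i\,\eps^{1/2}.
\end{equation}
If $u\in\cA^1_\mu$, with $\mu\ge1$, vanishes for $r\ge2$, then
\begin{equation}\label{eq:transfer}
|x|^i|\nabla^i(u\circ\Pi)|\le C_i\,\eps^{1/2}|x|^{\mu-1}.
\end{equation}
Here $\nabla$ includes both the $x$ and the $y$ derivatives.
\end{lemma}

\begin{proof}
For $r\le3$ we have $w\in\cA^1_1$, and for $r\ge2$ we have $w=w_{\bC}$. Hence $|p|^i|\nabla_S^iw|\le C_i\eps^{1/2}$ on all of $S\times\R^\ell$. In each fixed slice, this gives the bound for $F-s_\eps$.

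Use $(p,y,F)$ as coordinates, so that $x=\Psi+F\nu_w$. Where $r\le3$, the operators $r\partial_x$, and $\partial_y$ at fixed $x$, are linear combinations of $\sD$, $r\partial_F$, and $\partial_y$ at fixed $(p,F)$. The coefficients are smooth functions of $F/r$ with values in $\cA^0_0$. It follows that
\[
|x|^i|\nabla_x^i\partial_y^\alpha(u\circ\Pi)|\le C|p|^{-1}r^\mu\eps^{-1/2}=C\eps^{1/2}r^{\mu-1}.
\]
Since $|x|\le3$ on the support of $u\circ\Pi$, this proves \eqref{eq:transfer}.

Finally, $V\in\cA^1_1$, and $V$ vanishes for $r\ge2$ because the slices do not move there. By \eqref{eq:F}, the bound for $\nabla_yF$ is the case $u=V_i$, $\mu=1$.
\end{proof}

\section{The metric and the subcalibration}\label{sec:insertion-proof}

This section completes the proof of the insertion result. The width of the neighborhood of $M$ is fixed first, and $\tau_0$ is decreased afterwards.

\begin{proof}[Proof of Proposition~\ref{prop:insertion}]
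\step{Step 1. The rescaled data.}
On $\cT_\eps$, define
\[
h_\eps=\eps\,h(x/\eps),\qquad a_\eps=\eps^{-2}a(x/\eps),\qquad Y_\eps=\bigl(\eps^{-1}Y(x/\eps),0\bigr).
\]
By homogeneity, these fields do not depend on $y$ where $|x|>R_0\eps(y)$. Where $|x|\le R_0\eps(y)$, the quantities $|x|$ and $\eps$ are comparable, and \eqref{eq:scale} applies. In both regions,
\begin{equation}\label{eq:data}
|x|^i|\nabla^i\nabla_yh_\eps|+|x|^{i+3}|\nabla^i\nabla_ya_\eps|+|x|^{i+2}|\nabla^i\nabla_yY_\eps|\le C_i\,\eps^{1/2}.
\end{equation}

Fix $\sigma>0$ such that $2\sigma h\le c_0|x|/4$ on $\cT$. For small $\tau_0$, the set
\[
\cT':=\{(x,y)\in\cT_\eps:|F|\le2\sigma h_\eps\}
\]
is closed in $\R^{n+1}$. Each of its points is joined to $M$ by a segment that is normal to the slice and lies in $\cT_\eps$.

We have $M=\{F=0\}$ and $|\nabla F|\ge1$. Hence \eqref{eq:F-bounds} gives the normal neighborhood and the curvature bounds in (b). The bounds for $w$ were noted in the proof of Lemma~\ref{lem:ambient}.

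\step{Step 2. The conformal factor.}
Define
\begin{equation}\label{eq:f}
f:=-\chi\Bigl(\frac{2|F|}{\sigma h_\eps}\Bigr)\,F\cdot\Bigl(\frac H{\sqrt{1+|V|^2}}\Bigr)\circ\Pi,
\end{equation}
extended by zero outside $\cT'$. The last factor comes from the function $\cE(w)/(r(1+|V|^2))$. By \eqref{eq:flat-error}, this function lies in $\cA^1_\mu$ for every $\mu$, and it vanishes for $r\ge2$. Using \eqref{eq:F-bounds}, \eqref{eq:transfer}, and \eqref{eq:data}, we obtain
\begin{equation}\label{eq:f-bounds}
|x|^i|\nabla^if|\le C_{i,\mu}\,\eps^{1/2}|x|^\mu\qquad\text{for all }i,\mu\ge0.
\end{equation}
Taking $\mu=i$ proves the estimate in (a). The statements about $\{|x|\ge3\}$ hold by construction.

Put $\cX:=e^f\cX(F,a_\eps,Y_\eps)$. On $M$, the function $f$ vanishes and $\cX=\mathbf n$. Since $|\nabla F|=\sqrt{1+|V|^2}$ there, \eqref{eq:f} gives $\mathbf n\cdot\nabla f=-H$. Also $\nabla F\cdot Y_\eps^\top=0$. Thus
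\begin{equation}\label{eq:div-zero}
\dv\cX=H+\mathbf n\cdot\nabla f=0\qquad\text{on }M.
\end{equation}

\step{Step 3. The strict inequalities persist.}
Fix a point $(x_0,y_0)\in\cT_\eps$. We compare $(F,h_\eps,a_\eps,Y_\eps,f)$ with the data $(s_\eps,h_\eps,a_\eps,Y_\eps,0)$ in which $\eps$ is frozen at the constant value $\eps(y_0)$. The frozen data do not depend on $y$. They satisfy \eqref{eq:M1}--\eqref{eq:M3}, because these inequalities and the field $\xi$ are invariant under dilations.

Rescale so that $|x_0|=1$. By \eqref{eq:F-bounds}, \eqref{eq:data}, and \eqref{eq:f-bounds}, the derivatives of order at most three of the two sets of data differ by $O(\tau_0^{1/2})$ at the given point. The left sides of \eqref{eq:M1}--\eqref{eq:M3} are smooth functions of these derivatives and of the value of $\xi$. That value is the same in both cases. For small $\tau_0$, we conclude that
\begin{align}
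2a_\eps-|Y_\eps|^2-a_\eps^2F^2&>0&&\text{on }\cT_\eps,\label{eq:P1}\\
\nabla_xF\cdot\nabla_x(\dv\cX)&>0&&\text{on }\cT_\eps,\label{eq:P2}\\
(\xi-\cX)\cdot(\nabla F-F\nabla\log h_\eps)&>0&&\text{where }\sigma h_\eps\le|F|\le2\sigma h_\eps.\label{eq:P3}
\end{align}
For \eqref{eq:P3}, note that on the indicated set the right side of \eqref{eq:M3} is at least $c\sigma^2$, and $\sigma$ has already been fixed.

By \eqref{eq:near-norm} and \eqref{eq:P1}, $|\cX|\le e^f$. Integrating \eqref{eq:P2} along the normal segments of the slices, and starting from \eqref{eq:div-zero}, we find
\begin{equation}\label{eq:sign}
F\dv\cX\ge0\qquad\text{on }\cT'.
\end{equation}

\step{Step 4. Transition to the foliation.}
Define
\[
\zeta:=\chi\Bigl(\frac{|F|}{\sigma h_\eps}\Bigr),\qquad X:=\zeta\cX+(1-\zeta)\xi,
\]
with $\zeta=0$ outside $\cT'$. The estimates above give (c) with $X'=\zeta\cX$. By \eqref{eq:f}, $f=0$ wherever $\zeta<1$. Hence $|X|\le e^f$ everywhere, and $X=\mathbf n=e^f\nu_E$ on $M$.

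Since $\dv\xi=0$, we have
\[
\dv X=\zeta\dv\cX
+\frac{\operatorname{sgn}F}{\sigma h_\eps}\,
\Bigl|\chi'\Bigl(\frac{|F|}{\sigma h_\eps}\Bigr)\Bigr|\,
(\xi-\cX)\cdot(\nabla F-F\nabla\log h_\eps)
\]
on $\cT'$, and $\dv X=0$ elsewhere. By \eqref{eq:sign} and \eqref{eq:P3}, each term has the sign of $F$ or vanishes. Thus $\dv X\le0$ in $E$ and $\dv X\ge0$ outside $E$. This proves (d).
\end{proof}

\section{Closed manifolds}\label{sec:closed}

We now prove Theorem~\ref{thm:closed}. Localizing a minimizer by enlarging the metric away from it is a standard device; see \cite{Smale,Zhang}. We give the details because our singular set is not discrete.

Apply Theorem~\ref{thm:main} to the Simons cone and the compact set $K$. We regard $M$, $E$, $g$, and the subcalibration $X$ for $g$ as defined in the given chart of $N$. Choose coordinate balls $B_1\Subset B_2\Subset B_3\Subset B_4$ with $\sing M\subset B_1$.

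\begin{lemma}\label{lem:extension}
Let $\widehat M\subset N$ be a compact cooriented hypersurface that agrees with $M$ in $B_4$ and is smooth elsewhere. There are a smooth metric $g_1$ on $N$ and a neighborhood $\cU$ of $\widehat M$, in which $\widehat M$ bounds an open set $\widehat E$, with the following property. For every smooth function $\omega\ge1$ equal to one on $\widehat M$, the set $\widehat E$ has a subcalibration in $(\cU,\omega g_1)$ whose length is less than one off $\widehat M$.
\end{lemma}

\begin{proof}
Choose a metric on $N$ that equals $g$ on $B_4$. The hypersurface $\widehat M$ is minimal in $B_4$. As in \eqref{eq:f}, a conformal change supported near $\widehat M\setminus B_4$ makes it minimal everywhere, without altering the metric on $B_3$. Call the resulting metric $g_2$, and let $t$ be the signed $g_2$-distance to $\widehat M$ near its smooth part.

Take a cutoff $\phi_1$ equal to one on $\overline{B_2}$ and supported in $B_3$. In a thin neighborhood $\cU$ of $\widehat M$, put
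\[
X_1=\phi_1X+(1-\phi_1)\nabla t.
\]
Then $|X_1|\le1$. On the smooth part of $\widehat M$, the field $X_1$ is the unit normal and its divergence vanishes. Hence $|\dv X_1|\le C|t|$ near $\widehat M\setminus B_2$.

Let $\phi_2\ge0$ be a smooth function on $\widehat M$ that vanishes in $B_1$ and equals one near $\widehat M\setminus B_2$. Extend it constantly along the normals, and set
\[
X_2=X_1+k\phi_2t^2\nabla t.
\]
The added divergence is $k\phi_2(2t+t^2\Delta t)$. If $k$ is large and $\cU$ is thin, then $X_2$ has the divergence signs in \eqref{eq:subcal} throughout $\cU$. Moreover, $|X_2|\le1+k\phi_2t^2$.

After shrinking $\cU$, choose a smooth $f_1\ge0$ on $N$ that vanishes on $\widehat M$ and satisfies $e^{f_1}>1+k\phi_2t^2$ on $\cU\setminus\widehat M$. By \eqref{eq:weighted}, the metric $g_1=e^{2f_1/n}g_2$ has the stated property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
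Choose a coordinate ball $B\supset\overline{B_4}$ whose boundary is transverse to $M$. Let $E'$ be obtained from $E\cap B$ by rounding the corner outside $\overline{B_4}$. No component of $\R^{n+1}\setminus M$ is bounded, since otherwise adding it to $E$ or removing it from $E$ would lower the perimeter. Therefore $N\setminus\overline{E'}$ is connected, and $E'$ has finitely many components, all of which extend beyond $\overline{B_4}$.

\step{Step 1. The cycle in part (i).}
Write $\alpha=q\alpha_0$, where $q\ge1$ and $\alpha_0$ is primitive. By Meeks--Patrusky~\cite{MP}, a primitive class of codimension one is represented by a connected, embedded, oriented hypersurface $\Sigma$. It does not separate $N$, and we may assume that it is disjoint from $\overline B$.

Join each component of $E'$ to $\Sigma$ by a thin solid tube outside $\overline{B_4}$, ending on the side toward which the normal of $\Sigma$ points. Add to $\Sigma$ the boundary of the union of $E'$ and these tubes. The end disks cancel. After smoothing the corners, we obtain a hypersurface $\widehat M$ in the class $\alpha_0$ that agrees with $M$ in $B_4$. Its complement is connected, because the tubes open into the other side of $\Sigma$.

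\step{Step 2. Homological minimality.}
Take $g_1$ and $\cU$ from Lemma~\ref{lem:extension}. Since $N\setminus\widehat M$ is connected, there is a neighborhood $\cU'\Subset\cU$ of $\widehat M$ such that $N\setminus\cU$ lies in a single component of $N\setminus\overline{\cU'}$. Choose $\omega\ge1$ equal to one on $\widehat M$ and to a large constant $\lambda^2$ outside a fixed neighborhood $\cU''\Subset\cU'$ of $\widehat M$.

Let $T$ minimize mass in $\alpha$ for $\omega g_1$. If its support contained a point outside $\cU'$, the monotonicity formula in a $g_1$-ball of fixed radius would give mass at least $c\lambda^n$. This is impossible for large $\lambda$, since the mass of $q\widehat M$ does not depend on $\lambda$.

Thus $T=q\widehat M+\partial\vartheta$, where $\vartheta$ is an integer valued $BV$ function that is locally constant outside $\overline{\cU'}$. After subtracting a constant, we may assume that $\vartheta$ has compact support in $\cU$. Lemma~\ref{lem:comparison}, applied to $u=q\one_{\widehat E}+\vartheta$, shows that $q\widehat M$ is minimizing.

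The equality case of that lemma shows that $T$ is supported in $\widehat M$. Hence $\vartheta$ is constant on the connected set $N\setminus\widehat M$, and $T=q\widehat M$. This proves (i).

\step{Step 3. The metric in part (ii).}
Join the components of $E'$ by thin solid tubes outside $\overline{B_4}$. This gives an open set $\widehat E\subset N$ with boundary $\widehat M$ such that both sides of $\widehat M$ are connected. Take $g_1$ and $\cU$ from Lemma~\ref{lem:extension}.

Choose smooth compact connected domains $N_\pm$, one on each side of $\widehat M$. We require that their interiors cover $N\setminus\cU$ and that each occupies at least $99$ percent of the $g_1$-volume of its side. Choose $\omega$ equal to one on $\widehat M$, equal to a constant $\lambda_\pm^2$ on $N_\pm$, and between $1$ and $\lambda_\pm^2$ elsewhere on the corresponding side. The constants $\lambda_\pm$ can be taken arbitrarily large in such a way that the two sides have equal volume for $\omega g_1$. The perimeter $P_0$ of $\widehat E$ does not depend on $\lambda_\pm$.

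\step{Step 4. The isoperimetric property.}
Let $\Omega$ have half the total volume and perimeter at most $P_0$ for $\omega g_1$. Its $g_1$-perimeter in $N_\pm$ is at most $P_0\lambda_\pm^{-n}$. By the relative isoperimetric inequality, in each of $N_\pm$ either $\Omega$ or its complement has $g_1$-volume $o(1)$ as $\lambda_\pm\to\infty$. The volume constraint forces opposite alternatives in the two domains. After replacing $\Omega$ by its complement if necessary, the set $W=\Omega\triangle\widehat E$ has $g_1$-volume $o(1)$ in both.

Fix one of the two domains, and let $N^t$ be the set of its points at $g_1$-distance greater than $t$ from its boundary. Here $0<t<t_0$, and $t_0$ is fixed so small that $\partial N^t$ is smooth and the part of the domain outside $N^{t_0}$ is compactly contained in $\cU$. Let $\mu(t)$ be the $g_1$-volume of $W\cap N^t$. For almost every $t$, the trace of $W$ on $\partial N^t$ has $g_1$-area $-\mu'(t)$.

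We claim that
\begin{equation}\label{eq:slice}
-\mu'(t)\le P_{g_1}(W;N^t)
\end{equation}
on a set of $t$ of positive measure. Otherwise $\mu'<0$ almost everywhere, and the isoperimetric inequality for sets of small volume gives $\mu^{n/(n+1)}\le-C\mu'$. Since $\mu(0)=o(1)$, the function $\mu$ would then vanish on an interval, which is a contradiction.

Choose a regular value of $t$ satisfying \eqref{eq:slice}, and replace $\Omega$ by $\widehat E$ in $N^t$. The function $\omega$ is constant on the domain, so this does not increase the perimeter. After doing so on both sides, we obtain a set that agrees with $\widehat E$ outside a compact subset of $\cU$. By Lemmas~\ref{lem:extension} and \ref{lem:comparison}, its perimeter is at least $P_0$. Hence the perimeter of $\Omega$ is at least $P_0$, and $\widehat E$ is isoperimetric.
\end{proof}

\end{document}
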